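# Mordell–Weil fields of infinite degree over ℚ

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct algebraic extensions of ℚ of infinite degree over which every abelian variety has a finitely generated group of points, and every curve of genus at least 2 has finitely many points. The Galois group can be any procyclic group with finite Sylow subgroups. The main step is to show that an arbitrary abelian variety over a number field gains no points in infinitely many cyclic extensions of any given degree without small prime factors. The results are unconditional.

## 1. Introduction

A field is a *Mordell–Weil field* if every abelian variety over it has a finitely generated group of rational points (see for example [Ko]). Number fields have this property. Does any other algebraic extension of ℚ have it?

Mazur [Ma] conjectured in 1972 that cyclotomic $\mathbb Z_\ell$-extensions of number fields do. Parshin and Zarhin [ZP] conjectured that curves of genus at least 2 have finitely many points over those fields. See [SV] for a recent account. To my knowledge, no infinite algebraic extension of ℚ was known to have either property.

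### Earlier results

- By work of Kato [Ka], Rohrlich [Ro] and Ribet, an elliptic curve defined over ℚ has a finitely generated group of points over the cyclotomic $\mathbb Z_\ell$-extension of ℚ. The proof uses modularity.
- Mazur and Rubin, with Larsen [MR], treat a *simple* abelian variety $A/K$ whose geometric endomorphisms are all defined over $K$. For a set of primes $\ell$ of positive density, they find infinitely many cyclic $L/K$ of degree $\ell^n$ with $A(L)=A(K)$. Iteration gives an infinite extension adapted to this one variety.
- Smith [Sm2] determines the distribution of $\ell^\infty$-Selmer groups in twist families, under hypotheses on the Galois module.
- Fischer and Nordentoft [FN], extending Kriz and Nordentoft [KN], allow non-simple varieties. If $A/\mathbb Q$ is *modular of analytic rank zero*, they show that $A(L)$ is finite for many $L$ with any given abelian Galois group whose order has only large prime factors.
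- Viray and Vogt [VV] show that a curve without rational points, whose Jacobian has *rank zero*, has finitely many cyclic points of each large prime degree.

### New results

**Theorem 1.** *Choose an integer $n_\ell\ge0$ for each prime $\ell$, and a finite set $\Sigma_0$ of places of ℚ. There is a Galois extension $L_\infty/\mathbb Q$ with group $\prod_\ell\mathbb Z/\ell^{n_\ell}$, split completely at $\Sigma_0$, with the following properties. For every finitely generated field extension $\mathcal K$ of $L_\infty$:*

*(a) $A(\mathcal K)$ is finitely generated for every abelian variety $A/\mathcal K$;*

*(b) $X(\mathcal K)$ is finite for every smooth projective geometrically connected curve $X/\mathcal K$ of genus at least 2.*

*If infinitely many $n_\ell$ are nonzero, there are continuum many such fields $L_\infty$.*

Every other procyclic group has a factor $\mathbb Z_\ell$. Statement (a) for such a group would imply Mazur's conjecture for $\ell$, which we do not prove.

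**Theorem 2.** *Let $A$ be any abelian variety over a number field $K$. There is a constant $\ell_0$ with the following property. Let $m>1$ have all its prime factors greater than $\ell_0$, and let $\Sigma_0$ be a finite set of places of ℚ. Then there are infinitely many cyclic extensions $L/\mathbb Q$ of degree $m$, split completely at $\Sigma_0$ and linearly disjoint from $K$, with $A(KL)=A(K)$.*

There is no hypothesis on simplicity, endomorphisms, modularity, rank, or the Tate–Shafarevich group. Unlike [FN], we do not treat non-cyclic groups or count the extensions.

### Method

We use the central idea of [MR]. The first Selmer groups of all twists of $A$ by characters of $\ell$-power order lie in the single space $H^1(\mathbb Q,A[\ell])$. Ramification at chosen primes changes their local conditions, while ramification at *silent* primes changes nothing.

Mazur and Rubin make the Selmer group vanish. For products, their approach would need Frobenius elements with a fixed vector on exactly one factor [MR, Remark 10.4]. These need not exist. For quadratic twists $E,E^a,E^b,E^{ab}$, a Galois element acts on each one as it does on at least one other.

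We instead let most of the Selmer group survive, and use a silent prime to control the *second* descent. The obstruction to that descent is a bilinear form. Its local term at a silent prime can be varied by Chebotarev's theorem until the form is nondegenerate (§6). This fails for "orthogonal" constituents of $A[\ell]$, where the variation is alternating. We remove their Selmer groups first, by moving the local conditions in a pencil (§5).

The form is modelled on the height pairing of Mazur and Tate [MT]. For quadratic twists, varying a Cassels–Tate pairing while keeping the Selmer group fixed appears in work of Smith [Sm1, Sm2] and Morgan [Mo]. Treating the prime factors of the degree one at a time is also done in [KN, FN].

## 2. Admissible primes

### Conventions

Let $G=\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$. Write $G_v$, $I_v$, $\mathrm{Fr}_v$ for a decomposition group, its inertia group and a Frobenius element. When Chebotarev's theorem supplies a prime $q$, we choose $G_q$ so that $\mathrm{Fr}_q$ equals the prescribed element. Selmer groups do not depend on these choices.

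Cochains are continuous and inhomogeneous. Until §7, $\ell$ is odd. We write $\mu_\ell$ additively and fix an isomorphism of groups $\mu_\ell\cong\mathbb F_\ell$. Let $\mathrm{inv}_v:H^2(G_v,\mu_\ell)\to\mathbb F_\ell$ be the local invariant.

We use the following standard facts ([Mi, Ch. I], [NSW, Ch. VII–VIII]). Here $N$ is a finite $\mathbb F_\ell[G]$-module and $N^D=\mathrm{Hom}(N,\mu_\ell)$.

**(F1)** The invariants of a class in $H^2(G,\mu_\ell)$ sum to zero. If they all vanish, so does the class.

**(F2)** Cup product pairs $H^1(G_v,N)$ and $H^1(G_v,N^D)$ perfectly. The Kummer images of dual abelian varieties are exact annihilators. Suppose $v\nmid\ell\infty$ and $N$ is unramified at $v$. Then the unramified subgroups are exact annihilators, and
$$|H^1_{\rm ur}(G_v,N)|=|N^{G_v}|,\qquad |H^1(G_v,N)|=|N^{G_v}|\,|(N^D)^{G_v}|.$$

**(F3)** (Greenberg–Wiles.) Let $W_v\subset H^1(G_v,N)$ be subgroups, equal to $H^1_{\rm ur}$ for almost all $v$. Their Selmer group and that of their annihilators satisfy
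$$\frac{|\mathrm{Sel}_W(N)|}{|\mathrm{Sel}_{W^\perp}(N^D)|}=\frac{|N^G|}{|(N^D)^G|}\prod_v\frac{|W_v|}{|N^{G_v}|}.$$

**(F4)** If $p\equiv1\pmod\ell$, then $\mathrm{Hom}(G_p,\mathbb F_\ell)$ has dimension 2, and cup product on it is alternating and nondegenerate.

### Admissibility

Call a simple $\mathbb F_\ell[G]$-module $N$ *orthogonal* if it has a nonzero equivariant bilinear pairing $N\times N\to\mu_\ell$, and every such pairing is symmetric. In that case, for $a\in\mathrm{End}_G(N)$, the pairing $(x,y)\mapsto\langle ax,y\rangle$ is symmetric too. Hence
$$\langle ax,y\rangle=\langle x,ay\rangle.\tag{1}$$

Let $A\ne0$ be an abelian variety over ℚ, and put $M=A[\ell]$. Call $\ell\ge5$ *admissible for $A$* if the following hold.

- **(A1)** There is a ℚ-isogeny $A\to A^\vee$ of degree prime to $\ell$, the module $M$ is semisimple, and $\mathrm{End}_{\mathbb Q}(A)\to\mathrm{End}_G(M)$ is surjective.
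- **(A2)** Some $z\in G$ acts on $M$ as a scalar $\lambda$ with $\lambda^2\neq1$.
- **(A3)** Some $\tau\in G$ fixes $\mu_\ell$ and has no nonzero fixed vector in $M$.
- **(A4)** We have $\sum\dim_{\mathbb F_\ell}N<\ell$, summing over the isomorphism classes of orthogonal simple summands $N$ of $M$.

By (A1) there is a perfect equivariant pairing $M\times M\to\mu_\ell$. So $\mu_\ell\subset\mathbb Q(M)$, and $z$ acts on $\mu_\ell$ by $\lambda^2$.

**Lemma 3.** *Every sufficiently large prime is admissible for $A$.*

*Proof.* For large $\ell$, (A1) is the mod $\ell$ form of Faltings' theorems ([Fa], [Za, §5.4]). Condition (A4) holds if $\ell>2\dim A$.

By a theorem of Serre ([Se]; see [Wi, Théorème 3]), there is an integer $\kappa\ge1$, independent of $\ell$, such that the image of $G$ in $\mathrm{Aut}(M)$ contains all $\kappa$-th powers of nonzero scalars. Assume $\ell-1>2\kappa$. Then (A2) holds.

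Assume also that $A$ has good reduction at $\ell$. Let $\sigma\in I_\ell$ lift a topological generator of tame inertia, and let $\omega$ be the mod $\ell$ cyclotomic character. By Raynaud [Ra, Cor. 3.4.4], each eigenvalue of $\sigma$ on $M$ has the form
$$\theta^{\,e_0+e_1\ell+\dots+e_{h-1}\ell^{h-1}},\qquad e_i\in\{0,1\}.$$
Here $\theta$ is the value at $\sigma$ of a fundamental character of some level $h$. It has order $\ell^h-1$, and $\omega(\sigma)=\theta^{1+\ell+\dots+\ell^{h-1}}$.

Choose $g\in G$ acting on $M$ as the scalar $\omega(\sigma)^{-\kappa}$, and put $\tau=\sigma^{2\kappa}g$. Then $\omega(\tau)=1$. The eigenvalues of $\tau$ have the form $\theta^s$ with $s=\kappa\sum_i(2e_i-1)\ell^i$. The sum is $\pm1$ modulo $\ell$, so
$$0<|s|\le\kappa\,\frac{\ell^h-1}{\ell-1}<\ell^h-1.$$
Thus no eigenvalue is 1, which proves (A3). ∎

**Lemma 4.** *Let $\ell$ be admissible for $A$. Let $E/\mathbb Q$ be abelian of degree prime to $2\ell$, with $E\cap\mathbb Q(M)=\mathbb Q$. Then $\ell$ is admissible for $A'=\mathrm{Res}_{E/\mathbb Q}A_E$.*

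*Proof.* Put $\Gamma=\mathrm{Gal}(\mathbb Q(M)/\mathbb Q)$ and $\Delta=\mathrm{Gal}(E/\mathbb Q)$. The group $G$ acts on $M'=A'[\ell]=M\otimes\mathbb F_\ell[\Delta]$ through its quotient $\Gamma\times\Delta$.

This module is semisimple, because it is semisimple over $\Gamma$ and $\ell\nmid|\Delta|$. Its endomorphism algebra is $\mathrm{End}_G(M)\otimes\mathbb F_\ell[\Delta]$, which is the image of $\mathrm{End}_{\mathbb Q}(A)\otimes\mathbb Z[\Delta]\subset\mathrm{End}_{\mathbb Q}(A')$. Weil restriction of the given isogeny completes (A1). The elements $(z,1)$ and $(\tau,1)$ give (A2) and (A3).

Let $N\subset M'$ be orthogonal. Each $\delta\in\Delta$ acts on $N$ as a $G$-endomorphism, and fixes $\mu_\ell$. By (1),
$$\langle x,y\rangle=\langle\delta x,\delta y\rangle=\langle\delta^2x,y\rangle.$$
Since $|\Delta|$ is odd, $\Delta$ acts trivially on $N$. Hence $N\subset(M')^\Delta\cong M$, and (A4) follows. ∎

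For a finite set of places $\Sigma$ and $n\ge1$, a *$(\Sigma,\ell^n)$-field* is a cyclic extension of ℚ of degree $\ell^n$ that is split completely at $\Sigma$ and totally ramified at two or more primes. Sections 3–6 prove the following.

**Theorem 5.** *If $\ell$ is admissible for $A/\mathbb Q$, then for all $\Sigma$ and $n$ there is a $(\Sigma,\ell^n)$-field $L$ with $A(L)=A(\mathbb Q)$.*

## 3. Auxiliary primes and Selmer groups

Fix $A,\ell,n,\Sigma$ as in Theorem 5. Enlarge $\Sigma$ to contain $\ell$, $\infty$ and the primes of bad reduction. Put $F=\mathbb Q(M,\mu_{\ell^n})$.

Replace $\tau$ by its prime-to-$\ell$ component in the procyclic group it generates. This does not change its eigenvalues on $M$. Now **$\tau$ acts trivially on every Galois $\ell$-extension of $\mathbb Q(\mu_\ell)$**.

Let $\mathcal N$ be a set of representatives for the simple summands of $M$. For $N\in\mathcal N$, let $k_N=\mathrm{End}_G(N)$, a finite field. Let $N^*\in\mathcal N$ be the member isomorphic to $N^D$. Fix perfect equivariant pairings $\langle\ ,\ \rangle:N\times N^*\to\mu_\ell$, subject to two rules.

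- If $N\ne N^*$, the pairings for $N$ and $N^*$ are transposes of each other.
- If $N=N^*$ is not orthogonal, its pairing is not symmetric.

**Lemma 6.** *(a) For each $N\in\mathcal N$, let $c_{N,1},\dots,c_{N,r_N}\in H^1(G,N)$ be linearly independent over $k_N$. Then evaluation of these classes maps $G_F$ onto $\prod_NN^{r_N}$.*

*(b) For a finite set $S$ of primes, the Kummer map $G_F\to\mu_{\ell^n}^S$ given by the roots $v^{1/\ell^n}$, $v\in S$, is surjective.*

*Proof.* The element $z$ is central in $\mathrm{Gal}(F/\mathbb Q)$, and $z-1$ is invertible on $N$ and on $\mu_\ell$. A central element acts trivially on cohomology. So $H^1(\mathrm{Gal}(F/\mathbb Q),-)$ vanishes for these modules, and restriction to $G_F$ is injective on $H^1(G,N)$ and $H^1(G,\mu_\ell)$.

In (a), the image is a $G$-submodule of a semisimple module. If it were proper, it would be killed by a nonzero $G$-map to some $N$. Then a nontrivial $k_N$-combination of the $c_{N,i}$ would vanish on $G_F$, a contradiction.

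In (b), the primes of $S$ remain independent in $F^\times/F^{\times\ell}$. By Kummer theory the map is surjective modulo $\ell$, hence surjective. ∎

Call a prime $q\notin\Sigma$ *split* if it splits completely in $F$. Call it *silent* if $q\equiv1\pmod{\ell^n}$ and $M^{\mathrm{Fr}_q}=0$. At a silent prime, $H^1(G_q,N)=0$ for all $N\in\mathcal N$, by (F2).

For a prime $q\equiv1\pmod{\ell^n}$, a *character of conductor $q$* will mean a surjection $\psi:G\to(\mathbb Z/q)^\times\to\mathbb Z/\ell^n$, where the first map is the cyclotomic character. It is totally ramified at $q$, unramified elsewhere, and trivial on $G_\infty$.

**Lemma 7.** *Let $S$ be a finite set of primes, and let $a_v\in\mathbb Z/\ell^n$ for $v\in S$. There are a silent prime $q\notin S$ and a character $\psi$ of conductor $q$ with $\psi(\mathrm{Fr}_v)=a_v$ for all $v\in S$.*

*Proof.* Identify $\mu_{\ell^n}$ with $\mathbb Z/\ell^n$. By Lemma 6(b), choose $\gamma\in G_F$ with Kummer image $(a_v)$. Choose $q\notin S\cup\Sigma$ with $\mathrm{Fr}_q=\tau\gamma$ on $F(v^{1/\ell^n}:v\in S)$.

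Since $\tau$ fixes $\mu_{\ell^n}$ and these roots, $q$ is silent. Moreover the $\ell^n$-th power residue symbol of $v$ at the chosen prime above $q$ is $a_v$. Take $\psi$ to be this symbol. ∎

For $v\in\Sigma$, let $W_v(M)\subset H^1(G_v,M)$ be the Kummer image of $A(\mathbb Q_v)$. By (A1) it is stable under $\mathrm{End}_G(M)$. For $N\in\mathcal N$, define the $k_N$-subspace
$$W_v(N)=\sum_{f\in\mathrm{Hom}_G(M,N)}f_*W_v(M).$$

**Lemma 8.** *The groups $W_v(N)$ and $W_v(N^*)$ are exact annihilators, and*
$$\prod_{v\in\Sigma}|W_v(N)|/|N^{G_v}|=1.$$

*Proof.* Let $i:N\to M$ and $j:M\to N$ be any $G$-maps with $ji=1$. Stability under $\mathrm{End}_G(M)$ gives
$$W_v(N)=j_*W_v(M)=i_*^{-1}W_v(M).$$
Let $j^t:N^*\to M$ be the adjoint of $j$, a split injection. A class $w$ annihilates $W_v(N)$ exactly when $j^t_*w\in W_v(M)^\perp=W_v(M)$. This means that $w\in W_v(N^*)$, proving the first claim.

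By (A1), $\mathrm{End}_{\mathbb Q}(A)/\ell=\mathrm{End}_G(M)$. Lift $ij$ to an idempotent $e\in\mathrm{End}_{\mathbb Q}(A)\otimes\mathbb Z_\ell$. For finite $v$, let $U_v$ be the pro-$\ell$ part of $A(\mathbb Q_v)$. Then $W_v(N)\cong eU_v/\ell eU_v$ and $N^{G_v}\cong eU_v[\ell]$, so the factor at $v$ is $\ell^{\,\mathrm{rank}\,eU_v}$. This rank is zero for $v\neq\ell$. For $v=\ell$, the logarithm shows that it is the trace of $e$ on $\mathrm{Lie}(A)\otimes\mathbb Q_\ell$.

Let $H^+\subset H_1(A(\mathbb C),\mathbb Z)$ be the part fixed by complex conjugation. As $\ell$ is odd, $W_\infty(N)=0$ and $M^{G_\infty}=H^+/\ell H^+$. So the factor at $\infty$ is $\ell^{-t}$, where $t$ is the trace of $e$ on $H^+\otimes\mathbb Q_\ell$.

Finally, $H^+\otimes\mathbb R\cong\mathrm{Lie}(A)\otimes\mathbb R$ as $\mathrm{End}_{\mathbb Q}(A)$-modules. The two trace functions therefore agree on $\mathrm{End}_{\mathbb Q}(A)$, and by linearity on $e$. The factors at $\ell$ and $\infty$ cancel. ∎

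Call a surjection $\chi:G\to\mathbb Z/\ell^n$ *allowed* if:

- $\chi(G_v)=0$ for all $v\in\Sigma$;
- every prime ramified for $\chi$ is totally ramified, and is either split or silent.

Write $\bar\chi=\chi\bmod\ell$. For $N\in\mathcal N\cup\{M\}$, put
$$W_v^\chi(N)=\begin{cases}W_v(N)&\text{if }v\in\Sigma,\\ \{g\mapsto\bar\chi(g)x:\ x\in N\}&\text{if $v$ is split and ramified for }\chi,\\ H^1_{\rm ur}(G_v,N)&\text{otherwise.}\end{cases}$$
Let $\mathrm{Sel}_\chi(N)\subset H^1(G,N)$ be the resulting finite Selmer group. Let $\mathrm{Sel}(N)$ be the group defined in the same way with $\chi=0$.

The conditions $W_v^\chi(N)$ and $W_v^\chi(N^*)$ are exact annihilators, by Lemma 8, (F2) and (F4). For $v\notin\Sigma$ we have $|W_v^\chi(N)|=|N^{G_v}|$. Also $N^G=(N^*)^G=0$ by (A2). So (F3) and Lemma 8 give
$$|\mathrm{Sel}_\chi(N)|=|\mathrm{Sel}_\chi(N^*)|\qquad(N\in\mathcal N).\tag{2}$$

## 4. The second descent

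Let $\chi$ be allowed and $N\in\mathcal N\cup\{M\}$. Let $N_\chi=N\oplus\varepsilon N$, where $\varepsilon^2=0$ and $g\in G$ acts by $(1+\varepsilon\bar\chi(g))g$. There is an exact sequence
$$0\to N\xrightarrow{\ \varepsilon\ }N_\chi\to N\to0.$$
A 1-cochain $c+\varepsilon b$ is a cocycle exactly when
$$dc=0,\qquad db=-\bar\chi\cup c.\tag{3}$$

Define $\widetilde W_v\subset H^1(G_v,N_\chi)$ as follows.

1. For $v\in\Sigma$, where $\chi$ is trivial, it is $W_v(N)\oplus\varepsilon W_v(N)$.
2. For $v\notin\Sigma$ unramified for $\chi$, it is $H^1_{\rm ur}(G_v,N_\chi)$.
3. For $v$ ramified and silent, it is $H^1(G_v,N_\chi)$, which is zero.
4. For $v$ ramified and split, it consists of the classes of the cocycles
$$f_x(g)=\bar\chi(g)x+\varepsilon\binom{\bar\chi(g)}2x,\qquad x\in N.$$

These conditions are respected by all $G$-maps between members of $\mathcal N\cup\{M\}$.

**Lemma 9.** *Reduction modulo $\varepsilon$ maps $\widetilde W_v$ onto $W_v^\chi(N)$. If $w\in H^1(G_v,N)$ and $\varepsilon w\in\widetilde W_v$, then $w\in W_v^\chi(N)$.*

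*Proof.* Cases 1 and 3 are immediate.

In case 2, surjectivity follows from $H^2(G_v/I_v,N)=0$. Inertia acts trivially on $N_\chi$, so a class is unramified exactly when its cocycles vanish on $I_v$. This gives the second claim.

In case 4, surjectivity is clear. Suppose $\varepsilon w$ is cohomologous to $f_x$. Since $G_v$ acts trivially on $N$, reduction gives $x=0$. Thus $\varepsilon w$ is a coboundary, and the coboundaries are the maps $g\mapsto\varepsilon\bar\chi(g)y$ with $y\in N$. ∎

Call $c\in\mathrm{Sel}_\chi(N)$ *liftable for $\chi$* if it is the reduction of a class in $H^1(G,N_\chi)$ whose localizations all lie in the $\widetilde W_v$.

**Proposition 10.** *Let $L$ be the field cut out by an allowed $\chi$. Suppose that, for every $N\in\mathcal N$, no nonzero class of $\mathrm{Sel}_\chi(N)$ is liftable. Then $\operatorname{rank}A(L)=\operatorname{rank}A(\mathbb Q)$.*

*Proof.* Let $\zeta\ne1$ be an $\ell^n$-th root of unity, and put $\mathcal O=\mathbb Z[\zeta]$ and $\pi=\zeta-1$. Let $B/\mathbb Q$ be the twist of a power of $A$ with
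$$B(\bar{\mathbb Q})=A(\bar{\mathbb Q})\otimes\mathcal O,\qquad g\text{ acting as }g\otimes\zeta^{\chi(g)}.$$
Then $B(\mathbb Q)\otimes\mathbb Q$ is the $\zeta^{-\chi}$-eigenspace of $A(L)\otimes\mathbb Q(\zeta)$. Every nontrivial character of $\mathrm{Gal}(L/\mathbb Q)$ has the form $\zeta^{-\chi}$. So it suffices to show that $B(\mathbb Q)$ is finite.

Since $\ell\ge5$, $\pi^3$ divides $\ell$. For $j\le3$, identify $M\otimes\mathcal O/\pi^j$ with $B[\pi^j]$ by $x\otimes\alpha\mapsto x\otimes\alpha\ell/\pi^j$. With $\varepsilon=\pi$, this gives $B[\pi]=M$ and $B[\pi^2]=M_\chi$. Multiplication by $\pi$ from $B[\pi^2]$ to $B[\pi]$ becomes reduction modulo $\varepsilon$.

We claim that the $\pi^2$-Kummer image of $B(\mathbb Q_v)$ lies in $\widetilde W_v$ for every $v$.

*Case 1.* Here $B(\mathbb Q_v)=A(\mathbb Q_v)\otimes\mathcal O$. If $\ell a'=a$, then $\pi^2(a'\otimes\alpha\ell/\pi^2)=a\otimes\alpha$. So the class of $a\otimes\alpha$ is $\alpha$ times the $\ell$-Kummer class of $a$.

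*Case 2.* The variety $B$ has good reduction at $v\ne\ell$, so its Kummer classes are unramified.

*Case 3.* There is nothing to check.

*Case 4.* Inertia acts trivially on $A[\ell^\infty]$, and $\chi(I_v)=\mathbb Z/\ell^n$. Hence $B(\mathbb Q_v)[\ell^\infty]\subset B[\pi]$. As $v\ne\ell$, this torsion group surjects onto $B(\mathbb Q_v)/\ell B(\mathbb Q_v)$. The point $x\otimes\ell/\pi$ equals $\pi^2y$ with $y=x\otimes\ell/\pi^3$. Expanding $(1+\pi)^{\chi(g)}$ gives $gy-y=f_x(g)$.

This proves the claim. Now let $c\in H^1(G,M)$ be the $\pi$-Kummer class of a point of $B(\mathbb Q)$. It is the reduction of the $\pi^2$-Kummer class of that point. So for every $G$-map $f:M\to N$ with $N\in\mathcal N$, the class $f_*c$ lies in $\mathrm{Sel}_\chi(N)$ and is liftable. Thus $f_*c=0$.

Since $M$ is semisimple, $c=0$. Therefore $B(\mathbb Q)=\pi B(\mathbb Q)$, and the finitely generated $\mathcal O$-module $B(\mathbb Q)$ is finite. ∎

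## 5. The orthogonal constituents

**Lemma 11.** *Let $Y$ be a finite-dimensional $\mathbb F_\ell$-space with a symmetric bilinear form $[\ ,\ ]$. Let $X\subset Y\oplus Y$ be a subspace with $[x,y']=[y,x']$ for all $(x,y),(x',y')\in X$. Suppose the form is nondegenerate on $X_0=\{x:(x,0)\in X\}$. Then, for an indeterminate $t$, the map $(x,y)\mapsto x-ty$ is injective on $X\otimes\mathbb F_\ell(t)$.*

*Proof.* Otherwise, clearing denominators gives $(ty,y)\in X\otimes\mathbb F_\ell[t]$ with $y=\sum_{i=0}^dy_it^i$ and $y_d\neq0$. The coefficient of $t^{d+1}$ shows that $y_d\in X_0$. The coefficient of $t^d$ shows that $(y_{d-1},y_d)\in X$, where $y_{-1}=0$. Applying the hypothesis to this element and $(x',0)$ gives $[y_d,x']=0$ for all $x'\in X_0$. This contradicts nondegeneracy. ∎

**Proposition 12.** *There is an allowed $\chi$ with $\mathrm{Sel}_\chi(N)=0$ for every orthogonal $N\in\mathcal N$.*

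*Proof.* In this proof $N$ runs over the orthogonal members of $\mathcal N$. For each, choose a $k_N$-basis $c_{N,i}$ of $\mathrm{Sel}(N)$ and a vector $x_N\in N$ with $\langle x_N,x_N\rangle\neq0$.

By Lemma 6(a) and Chebotarev's theorem, there are distinct split primes $p_{N,i}$ with the following property. At the Frobenius of $p_{N,i}$, the class $c_{N,i}$ takes the value $x_N$, and all the other chosen classes vanish. Let $P$ be the set of these primes.

For $p\in P$, choose a character $\psi_p$ of conductor $p$, and put $\rho_p=\bar\psi_p|_{G_p}$. Let $u_p:G_p\to\mathbb F_\ell$ be the unramified character with $u_p(\mathrm{Fr}_p)=1$. Every element of $H^1(G_p,N)$ is uniquely $u_px+\rho_py$ with $x,y\in N$. By (F4), the local pairing of two such elements is
$$w_p\bigl(\langle x,y'\rangle-\langle y,x'\rangle\bigr)$$
for a constant $w_p\in\mathbb F_\ell^\times$.

Fix $N$. Give $Y=N^P$ the form $[x,y]=\sum_pw_p\langle x_p,y_p\rangle$. Let $R(N)$ be the Selmer group obtained from $\mathrm{Sel}(N)$ by dropping the conditions at $P$. Localization at $P$ gives a map $R(N)\to Y\oplus Y$. Its kernel lies in $\mathrm{Sel}(N)$, and so is zero by the choice of $P$. Let $X$ be its image.

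By (F1), $X$ satisfies the identity in Lemma 11. The space $X_0$ is the image of $\mathrm{Sel}(N)$. It is the orthogonal sum of the spaces $k_Nx_N$ in the coordinates $p_{N,i}$. The form is nondegenerate on it, since (1) gives $\langle ax_N,a^{-1}x_N\rangle=\langle x_N,x_N\rangle\ne0$ for $a\in k_N^\times$.

Now take indeterminates $t_p$, and consider
$$X\to Y,\qquad(x,y)\mapsto(x_p-t_py_p)_{p\in P}.\tag{4}$$
By Lemma 11, some minor $D_N$ of size $\dim X$ is a nonzero polynomial. It has degree at most $\dim_{\mathbb F_\ell}N$ in each $t_p$, since $t_p$ occurs in only that many rows. By (A4), $\prod_ND_N$ has degree less than $\ell$ in each variable. We can therefore choose values $t_p\in\mathbb F_\ell$ that make (4) injective for every $N$.

By Lemma 7, there is a character $\psi$ of silent conductor such that $\chi=\psi+\sum_{p\in P}\psi_p$ satisfies
$$\chi(G_v)=0\quad(v\in\Sigma),\qquad\bar\chi|_{G_p}=\rho_p+t_pu_p\quad(p\in P).$$
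Indeed, these requirements only prescribe $\psi(\mathrm{Fr}_v)$ at finitely many primes. The character $\chi$ is allowed. Its local condition at $p\in P$ is $x_p=t_py_p$. So $\mathrm{Sel}_\chi(N)$ is the kernel of (4), which is zero. ∎

## 6. One more silent prime

**Proposition 13.** *Let $\chi$ be as in Proposition 12. There are a silent prime $q$, unramified for $\chi$, and a character $\psi$ of conductor $q$, with the following properties. The character $\chi'=\chi+\psi$ is allowed, and for every $N\in\mathcal N$ no nonzero class of $\mathrm{Sel}_{\chi'}(N)$ is liftable for $\chi'$.*

*Proof.* **Step 1: global cochains.** Since $\tau-1$ is bijective on $N$, each class in $\mathrm{Sel}_\chi(N)$ has a unique cocycle $c$ with $c(\tau)=0$. Let $V_N$ be the $k_N$-space of these cocycles.

Taking adjoints gives an isomorphism $a\mapsto a^\dagger$ from $k_N$ to $k_{N^*}$. By (2), $V_N$ and $V_{N^*}$ have the same dimension $r_N$ over these fields. Call a biadditive map $\Phi$ on $V_N\times V_{N^*}$ *balanced* if $\Phi(ac,c')=\Phi(c,a^\dagger c')$ for all $a\in k_N$.

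The map $(c,c')\mapsto c\cup c'\in Z^2(G,\mu_\ell)$ is balanced. Its values are coboundaries, by (F1) and the orthogonality of the local conditions. Choose primitives on an $\mathbb F_\ell$-basis of $V_N\otimes_{k_N}V_{N^*}$, where $k_N$ acts on $V_{N^*}$ through $\dagger$. This gives a balanced map $(c,c')\mapsto\eta_{c,c'}\in C^1(G,\mu_\ell)$ with
$$d\eta_{c,c'}=c\cup c'.\tag{5}$$

Choose a finite Galois extension $\Omega_0/\mathbb Q$ containing $F$, such that $\chi$ and all the finitely many functions $c$ and $\eta_{c,c'}$ factor through its Galois group. Let $S$ consist of $\Sigma$ and the primes ramified in $\Omega_0$.

**Step 2: the contribution of $S$.** For $v\in S$, choose a $k_N$-linear map $c\mapsto b_{c,v}\in C^1(G_v,N)$ on $V_N$, such that $c+\varepsilon b_{c,v}$ is a cocycle on $G_v$ with class in $\widetilde W_v$. Lemma 9 permits this on a basis, after adjusting by coboundaries, and we extend linearly.

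By (3) and (5), both $b_{c,v}\cup c'$ and $\bar\chi\cup\eta_{c,c'}$ have coboundary $-\bar\chi\cup c\cup c'$. We may therefore define a balanced form
$$\beta_N(c,c')=\sum_{v\in S}\mathrm{inv}_v\bigl(b_{c,v}\cup c'-\bar\chi\cup\eta_{c,c'}\bigr).$$

**Step 3: choosing a product of commutators.** We find $\gamma\in[G_F,G_F]$ such that, for every $N$, the form
$$(c,c')\mapsto\beta_N(c,c')+\eta_{c,c'}(\gamma)\tag{6}$$
on $V_N\times V_{N^*}$ has zero left kernel.

Choose $k_N$-bases $c_{N,i}$ of the $V_N$. A balanced $\mathbb F_\ell$-valued form $\Phi$ has a square matrix $(m_{ij})$ over $k_N$, defined by
$$\Phi(ac_{N,i},c_{N^*,j})=\mathrm{Tr}_{k_N/\mathbb F_\ell}(am_{ij})\qquad(a\in k_N).$$
The left kernel of $\Phi$ is zero exactly when this matrix is invertible.

For $g,h\in G_F$, equation (5) reads $\eta(gh)=\eta(g)+\eta(h)-\langle c(g),c'(h)\rangle$. The cocycles $c,c'$ are homomorphisms on $G_F$, so they vanish on $[G_F,G_F]$. It follows that $\eta_{c,c'}$ is a homomorphism on $[G_F,G_F]$, and that
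$$\eta_{c,c'}(ghg^{-1}h^{-1})=\langle c(h),c'(g)\rangle-\langle c(g),c'(h)\rangle.\tag{7}$$

Fix an unordered pair $\{N,N^*\}$ and an index $1\le i\le r_N$. Then $N$ is not orthogonal, since $r_N>0$. By Lemma 6(a), we can choose $g,h\in G_F$ with the values below, and with all other values of all basis cocycles at $g$ and $h$ equal to zero.

- If $N\ne N^*$, take $c_{N,i}(g)=x$ and $c_{N^*,i}(h)=y$, where $\langle x,y\rangle\neq0$.
- If $N=N^*$, take $c_{N,i}(g)=x$ and $c_{N,i}(h)=y$, where $\langle x,y\rangle\ne\langle y,x\rangle$.

Let $\gamma_i=ghg^{-1}h^{-1}$. By (7), the matrix of the form $\eta(\gamma_i)$ for $N$ has exactly one nonzero entry, in position $(i,i)$. The same holds for $N^*$. The matrices for all other members of $\mathcal N$ are zero.

For $\gamma=\prod_i\gamma_i^{s_i}$, the matrix of (6) for $N$ is therefore
$$B_N+\mathrm{diag}(s_1d_1,\dots,s_{r_N}d_{r_N}),\qquad d_i\neq0,$$
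where $B_N$ is the matrix of $\beta_N$. Its determinant has degree at most one in each $s_i$, and the coefficient of $s_1\cdots s_{r_N}$ is nonzero. The same holds for $N^*$.

View both determinants as polynomials over $\bar{\mathbb F}_\ell$. Their product is nonzero and has degree at most $2<\ell$ in each variable. So some choice of $s_i\in\{0,\dots,\ell-1\}$ makes both matrices invertible. Multiplying the resulting elements over all pairs $\{N,N^*\}$ gives the required $\gamma$.

**Step 4: choosing $q$.** Let $\Omega=\Omega_0(v^{1/\ell^n}:v\in S\text{ finite})$. Choose $q\notin S$ with $\mathrm{Fr}_q=\tau\gamma$ on $\Omega$.

Both $\tau$ and $\gamma$ fix $\mu_{\ell^n}$ and the roots $v^{1/\ell^n}$. For $\gamma$, this holds because the roots generate an abelian extension of $F$. So $q$ is silent, and every prime of $S$ is an $\ell^n$-th power modulo $q$. Any character $\psi$ of conductor $q$ is thus trivial on $G_v$ for all $v\in S$. By (F4), we can scale $\psi$ by a unit so that
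$$\mathrm{inv}_q(\bar\psi\cup\theta)=-\theta(\mathrm{Fr}_q)\tag{8}$$
for every unramified homomorphism $\theta:G_q\to\mu_\ell$.

The character $\chi'=\chi+\psi$ is allowed, and $\mathrm{Sel}_{\chi'}(N)=\mathrm{Sel}_\chi(N)$. At places of $S$, the modules $N_\chi$, $N_{\chi'}$ and their conditions $\widetilde W_v$ coincide.

Every $c\in V_N$ satisfies $c(\tau\gamma)=c(\tau)+\tau c(\gamma)=0$. The image of $G_q$ in $\mathrm{Gal}(\Omega/\mathbb Q)$ is generated by $\tau\gamma$, so $c$ vanishes identically on $G_q$. By (5), each $\eta_{c,c'}|_{G_q}$ is then an unramified homomorphism.

Similarly, $\eta_{c,c'}$ is a homomorphism on the closed subgroup generated by $\tau$. That group has order prime to $\ell$, so $\eta_{c,c'}(\tau)=0$. Applying (5) to the pair $(\tau,\gamma)$ gives
$$\eta_{c,c'}(\mathrm{Fr}_q)=\eta_{c,c'}(\gamma).\tag{9}$$

**Step 5: reciprocity.** Suppose the class of $c\in V_N$ is liftable for $\chi'$. After adjusting by a coboundary, represent a lift by a cocycle $c+\varepsilon b$. For $c'\in V_{N^*}$, equations (3) and (5) show that
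$$Z=b\cup c'-\bar\chi'\cup\eta_{c,c'}$$
is a 2-cocycle on $G$. We compute its invariants.

- Let $v\in S$. By Lemma 9, $b-b_{c,v}$ is a cocycle on $G_v$ with class in $W_v^\chi(N)$, so it pairs to zero with $c'$. The places of $S$ therefore contribute $\beta_N(c,c')$ in total.
- Let $v\notin S\cup\{q\}$. On $G_v$, all the cochains in $Z$ factor through $G_v/I_v$. Since $H^2(G_v/I_v,\mu_\ell)=0$, the invariant is zero.
- On $G_q$ we have $c'=0$. Also $\bar\chi\cup\eta_{c,c'}$ has invariant zero, because both factors are unramified. By (8) and (9), $\mathrm{inv}_qZ=\eta_{c,c'}(\gamma)$.

By (F1), $c$ lies in the left kernel of (6). Hence $c=0$. ∎

**Proof of Theorem 5.** Let $L$ be the field cut out by $\chi'$. It is totally ramified at $q$ and at the primes ramified for $\chi$, of which there is at least one. So it is a $(\Sigma,\ell^n)$-field. By Propositions 10 and 13, $A(L)/A(\mathbb Q)$ is finite.

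We finish as in [MR]. If this quotient is nonzero, there are a prime $p$ and a point $x\in A(L)\setminus A(\mathbb Q)$ with $px\in A(\mathbb Q)$. Then $\mathbb Q(x)$ is unramified outside $\Sigma\cup\{p\}$. But every subfield of $L$ other than ℚ is ramified at two primes outside $\Sigma$. This is a contradiction. ∎

## 7. Proofs of Theorems 1 and 2

**Lemma 14.** *Let $\ell$ be admissible for an abelian variety $C/\mathbb Q$. Let $E$ be a compositum of finitely many cyclic fields whose degrees are powers of distinct odd primes other than $\ell$. Suppose each of these fields is totally ramified at two primes of good reduction for $C$. Then, for all $\Sigma$ and $n$, there are infinitely many $(\Sigma,\ell^n)$-fields $L$ with $C(EL)=C(E)$.*

*Proof.* A subfield of $E$ other than ℚ contains a nontrivial subfield of one of the given cyclic fields. It is therefore ramified at a prime of good reduction different from $\ell$. Since $\mathbb Q(C[\ell])$ is unramified at such primes, $E\cap\mathbb Q(C[\ell])=\mathbb Q$.

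By Lemma 4, Theorem 5 applies to $\mathrm{Res}_{E/\mathbb Q}C_E$. As $E\otimes L=EL$, it gives one field $L$ as required. Adding the ramified primes of the fields already found to $\Sigma$ gives a new one. ∎

**Proof of Theorem 2.** We may assume $A\ne0$. Put $C=\mathrm{Res}_{K/\mathbb Q}A$. By Lemma 3, choose $\ell_0$ so that all larger primes are admissible for $C$. Let $\Sigma$ contain $\Sigma_0$, the bad primes of $C$, and the primes ramified in $K$.

Apply Lemma 14 successively to the prime powers exactly dividing $m$, starting from $E=\mathbb Q$. This gives infinitely many cyclic fields $L$ of degree $m$, split at $\Sigma$, with $C(L)=C(\mathbb Q)$. The field $L\cap K$ is unramified at every prime, so it is ℚ. Thus $K\otimes L=KL$, and $A(KL)=A(K)$. ∎

**Proof of Theorem 1.** First note that infinitely many $(\Sigma,\ell^n)$-fields exist for every prime $\ell$, including 2. Take two primes outside $\Sigma$ that split completely in $\mathbb Q(\mu_{2\ell^n},v^{1/\ell^n}:v\in\Sigma\text{ finite})$. The sum of two characters of order $\ell^n$ with these conductors cuts out such a field.

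*Construction.* List the primes as $\ell_1=2<\ell_2<\cdots$, and write $n_j=n_{\ell_j}$. List the nonzero abelian varieties over ℚ, up to isomorphism, as $A_1,A_2,\dots$. We choose cyclic fields $L_j$ of degree $\ell_j^{n_j}$ inductively, and put
$$E_j=L_1\cdots L_j,\qquad C_j=\mathrm{Res}_{E_j/\mathbb Q}\,(A_1\times\dots\times A_j)_{E_j}.$$

At step $j$, let $\Sigma_j$ consist of $\Sigma_0$ and the bad primes of $C_1,\dots,C_{j-1}$. If $n_j=0$, put $L_j=\mathbb Q$. Otherwise there are two cases.

- If $\ell_j$ is admissible for none of $C_1,\dots,C_{j-1}$, let $L_j$ be any $(\Sigma_j,\ell_j^{n_j})$-field.
- Otherwise, let $i<j$ be the largest index for which $\ell_j$ is admissible for $C_i$. Put $E=L_{i+1}\cdots L_{j-1}$. Its nontrivial factors have odd degree, and each is totally ramified at two good primes for $C_i$. By Lemma 14, choose a $(\Sigma_j,\ell_j^{n_j})$-field $L_j$ with $C_i(EL_j)=C_i(E)$.

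In the second case, $E_i\otimes E=E_{j-1}$ and $E_i\otimes EL_j=E_j$. So
$$A_s(E_j)=A_s(E_{j-1})\qquad\text{for all }s\le i.\tag{10}$$

Let $L_\infty=\bigcup_jE_j$. It has the required Galois group and is split at $\Sigma_0$. Each step with $n_j>0$ allows infinitely many choices, and $L_\infty$ determines every $L_j$. This gives continuum many fields when infinitely many $n_j$ are positive.

*Abelian varieties over ℚ.* Fix $s$. By Lemma 3, $\ell_j$ is admissible for $C_s$ for all large $j$. For such $j>s$, either $L_j=\mathbb Q$ or the second case applies with $i\ge s$. By (10), the groups $A_s(E_j)$ are eventually constant. So $A_s(L_\infty)$ is finitely generated, by the Mordell–Weil theorem.

*Finite extensions.* Let $\mathcal K/L_\infty$ be finite, and let $A/\mathcal K$ be an abelian variety. Choose a number field $K\subset\mathcal K$ over which $A$ has a model, and with $KL_\infty=\mathcal K$. Then $\mathcal K$ is a factor of the algebra $K\otimes_{\mathbb Q}L_\infty$. So $A(\mathcal K)$ is a direct factor of $(\mathrm{Res}_{K/\mathbb Q}A)(L_\infty)$, which is finitely generated.

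*Finitely generated extensions.* Let $k$ be the algebraic closure of $L_\infty$ in $\mathcal K$. It is finite over $L_\infty$, and $\mathcal K/k$ is finitely generated and regular. The Lang–Néron theorem [LN] says that $A(\mathcal K)$ is finitely generated modulo the $k$-points of the $\mathcal K/k$-trace of $A$. Those points form a finitely generated group by the previous paragraph. This proves (a).

*Curves.* If $X(\mathcal K)$ is nonempty, use a point to embed $X$ in its Jacobian $J$. By (a), there is a subfield $K_0\subset\mathcal K$, finitely generated over ℚ, over which $X$, the base point and generators of $J(\mathcal K)$ are all defined. Then $X(\mathcal K)=X(K_0)$. This set is finite by Faltings' theorem for finitely generated fields [FW, Ch. VI]. This proves (b). ∎
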